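\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathtools,esint,enumitem,a4wide}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{openproblem}[theorem]{Open Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\pl}{\partial}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}

\title[Regularity of Schatten $p$-harmonic maps]{Regularity of Schatten $p$-harmonic maps from surfaces and a directional Kato inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

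\begin{abstract}
We consider maps from a surface that are critical for the energy $\int (s_1^p+s_2^p)$, where $p>2$ and $s_1,s_2$ are the singular values of the differential. Daskalopoulos and Uhlenbeck \cite{DU} use them to approximate Thurston's best Lipschitz maps, and obtained H\"older continuity with every exponent below one. We prove $C^{1,\alpha}$ regularity for every $p>2$ and every closed target. The main tool is a Kato-type inequality in the frame of singular directions, in the spirit of Mazowiecka and Mi\'skiewicz \cite{MM}. We also answer the question of univalence between closed hyperbolic surfaces. The minimizer homotopic to a diffeomorphism is always a $C^1$ limit of diffeomorphisms, but for every $p>2$, and in the limit $p\to\infty$, it can collapse an open annulus onto a geodesic.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns \emph{Schatten $p$-harmonic maps}, that is, critical points of the energy
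\begin{equation}\label{eq:energy}
 J_p(u)\coloneqq\frac1p\int_{\cM}\big(s_1^p+s_2^p\big)\qquad\text{for }u\in W^{1,p}(\cM,\cN).
\end{equation}
Here $\cM$ is a Riemannian surface, $\cN$ is a closed Riemannian manifold, and $s_1\ge s_2\ge0$ are the singular values of $du$. For $p=2$ these are ordinary harmonic maps, whose use in Teichm\"uller theory rests on two facts. Minimizers are smooth by the work of Morrey \cite{Morrey}, and between hyperbolic surfaces they are univalent:

\begin{theorem}[\cite{Sampson,SY}]\label{th:SY}
A harmonic map between closed hyperbolic surfaces which is homotopic to a diffeomorphism is a diffeomorphism.
\end{theorem}

For $p>2$ one usually works with $\int(s_1^2+s_2^2)^{p/2}$ instead. Minimizers of that energy on a surface are $C^{1,\alpha}$ by the theory of Uhlenbeck \cite{Uhlenbeck} and Hardt--Lin \cite{HL}. Univalence theorems for it are due to Iwaniec--Koski--Onninen \cite{IKO} and Adamowicz--J\"a\"askel\"ainen--Koski \cite{AJK}. However, its limit as $p\to\infty$ measures the Hilbert--Schmidt norm of $du$, while the Lipschitz constant is governed by $s_1$. For this reason Daskalopoulos and Uhlenbeck \cite{DU,DU2} based their analytic approach to Thurston's metric \cite{Thurston} on \eqref{eq:energy}. Among their results is the following.

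\begin{theorem}[\cite{DU}]
Let $\cM,\cN$ be closed hyperbolic surfaces. The homotopy class of a diffeomorphism contains a unique minimizer $u_p$ of $J_p$. The quantity $du_p\,(du_p^Tdu_p)^{(p-2)/4}$ lies in $W^{1,2}$, so $u_p$ is H\"older continuous with every exponent below one. Along a sequence $p\to\infty$, the maps $u_p$ converge uniformly to a map with the least Lipschitz constant in its homotopy class.
\end{theorem}

The obstacle to further regularity is that the integrand degenerates on the whole cone of matrices of rank at most one, and not only at the origin. It is also not a function of $|du|$, so the argument of \cite{Uhlenbeck} does not apply. To our knowledge it has remained open whether $u_p$ is $C^1$, or even Lipschitz, and whether it is a homeomorphism. We answer these questions.

\begin{theorem}\label{th:main}
Let $p>2$. Every Schatten $p$-harmonic map from a Riemannian surface into a closed manifold $\cN\subset\R^d$ is locally $C^{1,\alpha}$, with $\alpha=\alpha(p,d)>0$. It is smooth on the open set where its differential has rank two.
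\end{theorem}

\begin{theorem}\label{th:univalence}
Let $p>2$, let $\cM,\cN$ be closed oriented hyperbolic surfaces, and let $u_p$ minimize $J_p$ in the homotopy class of an orientation-preserving diffeomorphism.
\begin{enumerate}[label=(\alph*)]
\item The map $u_p$ is a $C^1$ limit of smooth diffeomorphisms.
\item For every $p>2$ there are $\cM,\cN$ of genus two for which $u_p$ maps an open annulus onto a closed geodesic.
\item There are $\cM,\cN$ of genus two for which every uniform limit of $u_p$ as $p\to\infty$ maps an open annulus onto a closed geodesic.
\end{enumerate}
\end{theorem}

Theorem \ref{th:main} needs neither minimality nor a curvature assumption. We do not find the best value of $\alpha$, but it is less than $1$ and at most $\frac2{p-2}$; see Section \ref{s:motivation}. Theorem \ref{th:univalence} shows that the analogue of Theorem \ref{th:SY} fails for every $p>2$. It also shows that $u_p$ cannot fold, since $\det du_p\ge0$ by (a).

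\smallskip
{\bf Outline of the proof of Theorem \ref{th:main}.}

By freezing coefficients, it is enough to treat maps $h$ from a flat disc to $\R^d$. Hole filling on round annuli, as in Morrey \cite{Morrey} and Widman \cite{Widman}, gives an inequality with an exponent smaller than one. This yields only logarithmic decay, but it suffices for the continuity of $\nabla h$. What remains is the case when $\nabla h$ is uniformly close to a matrix of rank one.

Here we use the idea behind the sharp Kato inequality of Mazowiecka and Mi\'skiewicz \cite{MM}; see \cite{MMT} for its latest development. On a two-dimensional domain, they write the system in bases that diagonalize the differential. The second derivatives then fall into independent groups, and one can estimate exactly the combination that is needed.

In our case one group describes the larger singular value and its direction in the domain. It satisfies a perturbed Cauchy--Riemann system. The other group describes the smaller singular value and the direction of the image, and it is strongly anisotropic. The image direction turns along the direction of maximal stretch at a rate smaller, by the factor $s_2^{(p-2)/2}$, than the full Hessian would allow. We call this the directional Kato inequality.

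The second group therefore admits hole filling on thin boxes. As in DiBenedetto's intrinsic scaling \cite{DiB}, their shape depends on the solution. To keep the boxes aligned with the direction of maximal stretch, we bend them along the streamlines of the stress. The first group has no such estimate on thin boxes. We control it by a weighted Calder\'on--Zygmund inequality, with a weight built from the boxes.

The closest regularity results we know concern the scalar orthotropic equation in the plane. There, continuity of the gradient was proved by Bousquet--Brasco \cite{BB} and Lindqvist--Ricciotti \cite{LR} using scalar maximum principles. For Theorem \ref{th:univalence} we combine Theorem \ref{th:main} with a minimum principle for the Jacobian and a continuity argument, in the tradition of \cite{SY,IKO,AJK}. The collapse is proved by the energy method for dead cores \cite{ADS}.

\smallskip
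{\bf Organization of the paper.} Section \ref{s:prelim} fixes the notation, and Section \ref{s:motivation} gives an example of degeneration. Continuity of the gradient is proved in Section \ref{s:continuity}. Section \ref{s:rankone} contains the Kato inequality and the estimate close to rank one, and Section \ref{s:general} completes the proof of Theorem \ref{th:main}. Theorem \ref{th:univalence} is proved in Sections \ref{s:diffeo} and \ref{s:collapse}. Elementary matrix inequalities are verified in Appendix \ref{s:matrix}.

\section{Preliminaries}\label{s:prelim}

\subsection{Schatten $p$-harmonic maps}
Throughout, $p>2$ and $\cN$ is isometrically embedded in $\R^d$, $d\ge2$. Unless stated otherwise, constants depend only on $p$ and $d$. We include a regularization parameter $\eps\ge0$. Let $F(s)=\frac1p(\eps^2+s^2)^{p/2}$, and for $A\in\R^{d\times2}$ with singular values $s_1\ge s_2$ put
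\begin{gather*}
 W_\eps(A)=F(s_1)+F(s_2),\\
 T_\eps(A)=DW_\eps(A)=A(\eps^2+A^TA)^{\frac{p-2}2},\qquad V_\eps(A)=A(\eps^2+A^TA)^{\frac{p-2}4}.
\end{gather*}
We often drop the index $\eps$. The map $V$ is a homeomorphism of $\R^{d\times2}$.

\begin{lemma}\label{lem:matrix}
Let $A,B\in\R^{d\times2}$ and $K=\eps+|A|+|B|$. Then:
\begin{enumerate}[label=(\alph*)]
\item $\langle T(A)-T(B),A-B\rangle\ge c|V(A)-V(B)|^2\ge c'|A-B|^p$;
\item $|T(A)-T(B)|\le CK^{\frac{p-2}2}|V(A)-V(B)|\le C'K^{p-2}|A-B|$;
\item if $\eps+s_2>0$, then $W$ is smooth near $A$ and
\[
 c(\eps+s_2)^{p-2}\le D^2W(A)\le C(\eps+s_1)^{p-2}.
\]
\end{enumerate}
\end{lemma}

We also use the standard inequality for $v(\xi)=(\eps^2+|\xi|^2)^{\frac{p-2}4}\xi$, $\xi\in\R^d$:
\begin{equation}\label{eq:vector}
 |v(\xi)-v(\xi')|\ge c\,(\eps+|\xi|+|\xi'|)^{\frac{p-2}2}|\xi-\xi'|.
\end{equation}

\begin{definition}
Let $J_{p,\eps}(u)=\int_\cM W_\eps(du)$. A map $u\in W^{1,p}_{\rm loc}(\cM,\cN)$ is a \emph{critical point} of $J_{p,\eps}$ if the first variation vanishes along $\pi(u+t\vp)$ for all $\vp\in C_c^\infty(\cM,\R^d)$. Here $\pi$ is the nearest point projection onto $\cN$. For $\eps=0$ we call $u$ \emph{Schatten $p$-harmonic}.
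\end{definition}

Since $p>2$, such maps are continuous. In isothermal coordinates, in which the metric is $e^{2\phi}|dx|^2$, they satisfy
\begin{equation}\label{eq:EL}
 \dv\mathbf T(x,\nabla u)=\mathbf f,\qquad \mathbf T(x,A)=e^{(2-p)\phi(x)}\,T_{\eps e^{\phi(x)}}(A).
\end{equation}
The term $\mathbf f$ is obtained by contracting $\mathbf T$ and $\nabla u$ with the second fundamental form of $\cN$. Thus $|\mathbf f|\le C(1+|\nabla u|^p)$, where $C$ also depends on $\cN$, $\phi$ and an upper bound for $\eps$.

\subsection{The flat system}
Most of our work concerns weak solutions $h\in W^{1,p}(B,\R^d)$, on a disc $B\subset\R^2$, of
\begin{equation}\label{eq:flat}
 \dv T_\eps(\nabla h)=0.
\end{equation}
By strict convexity, these are the unique minimizers of $\int W_\eps$ with their boundary values. The class of solutions is preserved by rotations of the domain and the target, by $h\mapsto h(rx)/r$, and by $(h,\eps)\mapsto(\Lambda h,\Lambda\eps)$. We write $V=V_\eps(\nabla h)$.

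\begin{lemma}\label{lem:cacc}
If $h$ solves \eqref{eq:flat}, then $V\in W^{1,2}_{\rm loc}$. For every constant matrix $A$ and every nonnegative $\vp\in C_c^\infty(B)$,
\begin{equation}\label{eq:cacc}
 \int\vp^2|\nabla V|^2\le C\int\vp|\nabla\vp|\,(\eps+|\nabla h|)^{\frac{p-2}2}\,|\nabla V|\,|\nabla h-A|.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Delta_t$ be a difference quotient in a coordinate direction. Test \eqref{eq:flat} with $\Delta_{-t}(\vp^2\Delta_t(h-Ax))$. By Lemma \ref{lem:matrix},
\[
 \int\vp^2|\Delta_tV|^2\le C\int\vp|\nabla\vp|\,K_t^{\frac{p-2}2}\,|\Delta_tV|\,|\Delta_t(h-Ax)|,
\]
where $K_t$ is the sum of $\eps$, $|\nabla h|$ and the translate of $|\nabla h|$. The last three factors are estimated in $L^{\frac{2p}{p-2}}$, $L^2$ and $L^p$. This bounds the left-hand side uniformly in $t$, so $V\in W^{1,2}_{\rm loc}$. All three factors then converge strongly as $t\to0$.
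\end{proof}

\section{Motivation: a solution with a dead core}\label{s:motivation}

Let the target be a hyperbolic surface. Near a geodesic we use Fermi coordinates $(a,g)$, in which the metric is $\cosh^2\!g\,da^2+dg^2$. With $\mathbf Q=(du^Tdu)^{\frac{p-2}2}$, the Euler--Lagrange equations of $J_p$ are
\begin{equation}\label{eq:fermi}
 \dv(\cosh^2\!g\;\mathbf Q\nabla a)=0,\qquad
 \dv(\mathbf Q\nabla g)=\cosh g\sinh g\,\langle\mathbf Q\nabla a,\nabla a\rangle.
\end{equation}

\begin{lemma}\label{lem:example}
On a flat disc centered at the origin there is a solution of \eqref{eq:fermi} with $a=x_1$ and $g=g(x_2)$, where $g=0$ for $x_2\le0$ and $g\sim c\,x_2^{p/(p-2)}$ as $x_2\to0^+$, with $c>0$.
\end{lemma}

\begin{proof}
For such maps the first equation holds automatically. The second reads
\[
 (|g'|^{p-2}g')'=\cosh^{p-1}\!g\,\sinh g.
\]
For $x_2>0$ define $g$ by
\[
 x_2=\int_0^g\Big(\frac{\cosh^pr-1}{p-1}\Big)^{-1/p}dr,
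\]
which converges because $2/p<1$. Then $(p-1)(g')^p=\cosh^pg-1$, and this gives both the equation and the asymptotics.
\end{proof}

Thus $\alpha\le\frac2{p-2}$ in Theorem \ref{th:main}. Moreover, scalar $p$-harmonic functions give solutions with values in a geodesic, so $\alpha<1$ for every $p>2$ by \cite{IM}. The example also shows that the Jacobian can vanish on an open set without vanishing identically. Section \ref{s:collapse} produces the same behavior on closed surfaces.

\section{Continuity of the gradient}\label{s:continuity}

From now on
\[
 \beta\coloneqq\frac{p-2}{p+2}\in(0,1),\qquad\text{so that}\qquad\frac1{1+\beta}=\frac12+\frac1p.
\]

\begin{theorem}\label{th:C1}
Let $h$ solve \eqref{eq:flat} in $B_2$, with $\eps+\|\nabla h\|_{L^p(B_2)}\le1$. Then $|\nabla h|\le C$ in $B_1$, and $\nabla h$ has a modulus of continuity in $B_1$ that depends only on $p$ and $d$.
\end{theorem}

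\begin{proof}
\textsc{Step 1}: Hole filling.

By \eqref{eq:cacc} with $A=0$, we have $\int_{B_{3/2}}|\nabla V|^2\le C$. Fix $x\in B_1$. Let $r_j=2^{-j-1}$ and $\Omega_j=B_{r_j}(x)\setminus B_{r_{j+1}}(x)$, and put
\[
 E_j=\int_{B_{r_j}(x)}|\nabla V|^2,\qquad a_j=E_j-E_{j+1},\qquad \bar V_j=\fint_{\Omega_j}V,\qquad \mu_j=1+|\bar V_j|.
\]
Choose $A$ with $V_\eps(A)=\bar V_j$. Lemma \ref{lem:matrix}(a) and the Poincar\'e inequality give
\begin{gather*}
 \fint_{\Omega_j}|\nabla h-A|^p\le Ca_j,\qquad \fint_{\Omega_j}(\eps+|\nabla h|)^p\le C\mu_j^2,\\
 |\bar V_{j+1}-\bar V_j|\le C(a_j+a_{j+1})^{1/2}.
\end{gather*}
Use \eqref{eq:cacc} with $\nabla\vp$ supported in $\Omega_j$. H\"older's inequality yields $E_{j+1}\le C\mu_j^{1-2/p}a_j^{1/2+1/p}$, that is,
\begin{equation}\label{eq:loghole}
 E_{j+1}^{1+\beta}\le C\mu_j^{2\beta}a_j.
\end{equation}

\textsc{Step 2}: Summation.

Let $\kappa=\frac{1-\beta}2$. We claim that
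\begin{equation}\label{eq:telescope}
 \sqrt{a_j}\le C\mu_j^\beta\,(E_j^\kappa-E_{j+1}^\kappa).
\end{equation}
If $a_j>E_{j+1}$, then $E_{j+1}<E_j/2$, and the claim follows from $\sqrt{a_j}\le E_j^{1/2}\le CE_j^\kappa$. If $0<a_j\le E_{j+1}$, then \eqref{eq:loghole} gives
\[
 \sqrt{a_j}=a_j/\sqrt{a_j}\le C\mu_j^\beta a_jE_{j+1}^{\kappa-1}.
\]
In this case $E_j\le2E_{j+1}$, so $a_jE_{j+1}^{\kappa-1}\le C(E_j^\kappa-E_{j+1}^\kappa)$, and the claim follows again.

Summing \eqref{eq:telescope}, we see that $M_k=\max_{j\le k}\mu_j$ satisfies $M_k\le C+CM_k^\beta$. As $\beta<1$, all $\mu_j$ are bounded by a constant. Summing \eqref{eq:loghole} now gives $jE_j^{1+\beta}\le C$. Moreover, $\bar V_j$ converges to a limit that differs from $\bar V_j$ by at most $CE_j^\kappa$.

For almost every $x$ this limit is $V(x)$. If $|x-x'|\le r_j$, the Poincar\'e inequality in $B_{r_{j-1}}(x)$ shows that the averages $\bar V_j$ at $x$ and at $x'$ differ by at most $CE_{j-1}^{1/2}$. Hence $V$ is bounded and has a universal modulus of continuity. By Lemma \ref{lem:matrix}(a), so does $\nabla h$.
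\end{proof}

\begin{remark}\label{rem:smooth}
For $\eps>0$ it follows that $h\in C^1\cap W^{2,2}_{\rm loc}$. Its derivatives solve a linear elliptic system with continuous coefficients, so $h$ is smooth by the classical theory \cite{Morrey}.
\end{remark}

\section{Regularity close to rank one}\label{s:rankone}

The following estimate is the core of the paper. Its constants do not depend on $\eps$.

\begin{theorem}\label{th:rankone}
There are $\eta,\gamma,C>0$ with the following property. Let $f_0\in\R^d$ be a unit vector and let $A_0x=x_1f_0$. If $0<\eps\le\eta$ and $h$ solves \eqref{eq:flat} in $B_2$ with $|\nabla h-A_0|\le\eta$, then $[\nabla h]_{C^{0,\gamma}(B_{1/4})}\le C$.
\end{theorem}

The map $h$ is smooth by Remark \ref{rem:smooth}. For small $\eta$, the larger singular value $s$ of $\nabla h$ is simple. Let
\[
 e_1=(\cos\psi,\sin\psi),\qquad e_2=(-\sin\psi,\cos\psi)
\]
be the singular directions, with $\psi$ close to $0$. We write $\pl_1,\pl_2$ for derivatives along $e_1,e_2$, and $\pl_{x_1},\pl_{x_2}$ for the coordinate derivatives. Then
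\[
 \pl_1h=sf,\qquad \pl_2h=\xi,\qquad |f|=1,\qquad \xi\perp f,
\]
and all these quantities are smooth. With
\[
 \varrho=(\eps^2+|\xi|^2)^{1/2},\qquad t=F'(s),\qquad \zeta=\varrho^{p-2}\xi,
\]
the stress is $T=t\,f\otimes e_1+\zeta\otimes e_2$. We have
\[
 |s-1|+|t-1|+|\psi|+|f-f_0|+\varrho\le C\eta.
\]
Let $P$ be the orthogonal projection onto $f^\perp$, and define
\[
 \cD_1=|\nabla s|^2+|\nabla\psi|^2,\qquad \cD_2=|\pl_2f|^2+\varrho^{p-2}|P\pl_2\xi|^2,\qquad \cD=\cD_1+\cD_2.
\]
The proof rests on three pointwise estimates.

\begin{lemma}\label{lem:ingredients}
If $\eta$ is small, then $c|\nabla V|^2\le\cD\le C|\nabla V|^2$, and the following hold.
\begin{enumerate}[label=(\alph*)]
\item Directional Kato inequality:
\[
 |\pl_1f|\le C\varrho^{\frac{p-2}2}\sqrt\cD,\qquad |\pl_1\xi|+|\pl_2f|+\varrho^{\frac{p-2}2}|\pl_2\xi|\le C\sqrt\cD.
\]
\item Bochner-type inequality:
\[
 \pl_1\xi\cdot\pl_2f-\pl_2\xi\cdot\pl_1f\ge\tfrac14\cD_2-C\eta^2\cD_1.
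\]
\item Cauchy--Riemann inequality:
\[
 |(p-1)\pl_{x_1}s+\pl_{x_2}\psi|+|\pl_{x_2}s-\pl_{x_1}\psi|\le C\eta\sqrt\cD.
\]
\end{enumerate}
\end{lemma}

The left-hand side of (b) is the exterior derivative of the $1$-form $\xi\cdot df$. We first deduce the theorem from the lemma.

\begin{proof}[Proof of Theorem \ref{th:rankone}]
By \eqref{eq:cacc} with $A=A_0$,
\begin{equation}\label{eq:small}
 \int_{B_{3/2}}\cD\le C\eta^2.
\end{equation}
We will prove that $\int_{B_r}\cD$ decays like a power of $r$, working only in $B_1$. We use parameters $c_0,\tau,\eta$, chosen small in this order, and we put
\[
 \lambda=1+c_0\tau^\beta\le\sqrt2.
\]
The constants $C$ do not depend on $\tau$ or $\eta$. They do not depend on $c_0$ until it is fixed in Step 5.

\textsc{Step 1}: Coordinates along the streamlines.

The vector field
\[
 S=T^Tf_0=t(f\cdot f_0)\,e_1+(\zeta\cdot f_0)\,e_2
\]
is divergence free, and $|S-(1,0)|\le C\eta$. Define $y_1=x_1$, and define $y_2$ by $\nabla y_2=(-S_2,S_1)$ and $y_2(0)=0$. Then $y-x$ is $C\eta$-Lipschitz in $B_1$. We extend it to $\R^2$ with the same property, so that $y$ is a bi-Lipschitz map of the plane.

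Call a curve \emph{horizontal} if $y_2$ is constant on it, and \emph{vertical} if $y_1$ is constant on it. Horizontal curves are tangent to $S$, so their unit tangents have $e_2$-component at most $C\varrho^{p-1}$. By Lemma \ref{lem:ingredients}(a), the derivatives with respect to arc length satisfy
\begin{equation}\label{eq:along}
\begin{aligned}
 &|\xi'|\le C\sqrt\cD,&&|f'|\le C\varrho^{\frac{p-2}2}\sqrt\cD&&\text{on horizontal curves},\\
 &|v(\xi)'|\le C\sqrt\cD,&&|f'|\le C\sqrt\cD&&\text{on vertical curves}.
\end{aligned}
\end{equation}

\textsc{Step 2}: The boxes.

We define numbers $\delta_j$ recursively, starting with $\delta_0=1$. Given $\delta_j$, put
\[
 r_j=2^{-j-1},\qquad k_j=\delta_j^{\frac{p-2}2},\qquad Q_j=\{|y_1|<r_j,\ |y_2|<k_jr_j\}.
\]
Dilations of boxes are taken in the coordinates $y$. By Fubini's theorem, there is $\sigma_j\in(\frac12,1)$ such that the horizontal and vertical parts of $\Gamma_j=\pl(\sigma_jQ_j)$ satisfy
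\begin{equation}\label{eq:good}
 k_jr_j\int_{\Gamma_j^{\rm hor}}\cD+r_j\int_{\Gamma_j^{\rm ver}}\cD\le C\int_{Q_j\setminus\frac12Q_j}\cD.
\end{equation}
Let $j_*$ be the first index for which $\max_{\Gamma_j}\varrho>\delta_j$, with $j_*=\infty$ if there is none. Set
\[
 \delta_{j+1}=\lambda^{-\frac1{p+2}}\delta_j\quad\text{for }j<j_*,\qquad \delta_{j+1}=\delta_j\quad\text{for }j\ge j_*.
\]
Then $j_*\ge1$, $Q_0\subset B_{3/4}$, $Q_{j+1}\subset\frac12Q_j$ and $k_{j+1}\ge k_j/2$. Also
\begin{equation}\label{eq:level}
 \delta_j^2k_j=\lambda^{-\min(j,j_*)/2}.
\end{equation}
If $j_*<\infty$, we write $\delta_*=\delta_{j_*}$. Finally, let
\[
 a_j=\int_{Q_j\setminus Q_{j+1}}\cD,\qquad b_j=\frac{a_j}{\delta_j^2k_j}.
\]

\textsc{Step 3}: Oscillation and hole filling.

By \eqref{eq:good} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:length}
 \int_{\Gamma_j^{\rm hor}}\sqrt\cD\le C\delta_j\sqrt{b_j},\qquad \int_{\Gamma_j^{\rm ver}}\sqrt\cD\le C\delta_jk_j\sqrt{b_j}.
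\end{equation}
Since $\delta_jk_j=\delta_j^{p/2}$, it follows from \eqref{eq:along} and \eqref{eq:vector} that
\begin{equation}\label{eq:osc}
 \osc_{\Gamma_j}\xi\le
 \begin{cases}
 C\delta_j\big(b_j^{1/2}+b_j^{1/p}\big)&\text{always},\\
 C\delta_j\,b_j^{1/2}&\text{if }\varrho\ge\delta_j/4\text{ on }\Gamma_j.
 \end{cases}
\end{equation}
The right sides of $\Gamma_{j+1}$ and $\Gamma_j$ are joined by horizontal segments at all heights $|y_2|<k_{j+1}r_{j+1}/2$. These segments lie in $Q_j\setminus Q_{j+2}$. By Fubini's theorem, one of them, say $I_j$, satisfies
\begin{equation}\label{eq:link}
 \osc_{I_j}\xi\le C\delta_j(b_j+b_{j+1})^{1/2}.
\end{equation}

For $J\ge0$ consider the statement
\begin{equation}\label{eq:H}
 \tfrac12\delta_*\le\varrho\le2\delta_*\quad\text{on }\Gamma_j\quad\text{whenever }j_*\le j<J.\tag{$H_J$}
\end{equation}
It is vacuous for $J\le j_*$. Assume \eqref{eq:H} and let $j<J$. Then $\varrho\le2\delta_j$ on $\Gamma_j$, so \eqref{eq:along} and \eqref{eq:length} give
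\[
 \int_{\Gamma_j}|df|\le C\delta_jk_j\sqrt{b_j}.
\]
A constant may be subtracted from $\xi$ in $\int_{\Gamma_j}\xi\cdot df$. Hence \eqref{eq:osc} shows that
\[
 \Big|\int_{\Gamma_j}\xi\cdot df\Big|\le
 \begin{cases}
 C\delta_j^2k_j\big(b_j+b_j^{1/(1+\beta)}\big)&\text{for }j<j_*,\\
 C\delta_j^2k_j\,b_j&\text{for }j\ge j_*.
 \end{cases}
\]
Young's inequality gives $b^{1/(1+\beta)}\le\tau+\tau^{-\beta}b$. We apply Stokes' theorem in $\sigma_jQ_j$ together with Lemma \ref{lem:ingredients}(b), and obtain
\begin{equation}\label{eq:hole}
 \int_{Q_{j+1}}\cD_2\le C\tau^{-\beta}a_j+C\tau\lambda^{-j/2}\,\mathbf 1_{\{j<j_*\}}+C\eta^2\int_{Q_j}\cD_1\qquad\text{for }j<J.
\end{equation}

\textsc{Step 4}: A weighted estimate for $\cD_1$.

Define
\[
 m=1+(\lambda-1)\sum_{j<J}\lambda^j\mathbf 1_{Q_{j+1}}.
\]
Thus $m=1$ outside $Q_0$, $m=\lambda^j$ on $Q_j\setminus Q_{j+1}$ for $j<J$, and $m=\lambda^J$ on $Q_J$.

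We claim that $m$ is a Muckenhoupt $A_1$ weight with a universal constant. This means that its maximal function is at most $Cm$ almost everywhere. Indeed, $m=\min(m_1(y_1),m_2(y_2))$, where each $m_i$ is even and nonincreasing on $(0,\infty)$. Both side lengths of the boxes shrink at least by half at every step, so $m_i(r/2)\le\sqrt2\,m_i(r)$. This implies $\frac1r\int_0^rm_i\le Cm_i(r)$, so each $m_i$ is an $A_1$ weight. The $A_1$ condition is preserved under minima and bi-Lipschitz changes of variables, which proves the claim.

Choose $\vp\in C_c^\infty(B_1)$ equal to $1$ on $B_{3/4}$. Put $\Sigma=\vp(s-1)$, $\Psi=\vp\psi$ and
\[
 g_1=(p-1)\pl_{x_1}\Sigma+\pl_{x_2}\Psi,\qquad g_2=\pl_{x_2}\Sigma-\pl_{x_1}\Psi.
\]
Then
\[
 (p-1)\pl_{x_1}^2\Sigma+\pl_{x_2}^2\Sigma=\pl_{x_1}g_1+\pl_{x_2}g_2.
\]
So $\nabla\Sigma$, and hence $\nabla\Psi$, is obtained from $(g_1,g_2)$ by Calder\'on--Zygmund operators with smooth homogeneous symbols. By \cite{CF}, such operators are bounded on $L^2(m\,dx)$ for every $A_1$ weight $m$, with norms controlled by its $A_1$ constant. Lemma \ref{lem:ingredients}(c) gives
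\[
 |g_1|+|g_2|\le C\eta\big(|\vp|\sqrt\cD+|\nabla\vp|\big).
\]
Using \eqref{eq:small} outside $Q_0$, we conclude that
\begin{equation}\label{eq:weighted}
 \int_{Q_0}\cD_1m\le C\eta^2\int_{Q_0}\cD m+C\eta^2.
\end{equation}

\textsc{Step 5}: Combining the two estimates.

Multiply \eqref{eq:hole} by $(\lambda-1)\lambda^j$ and sum over $j<J$. We use
\[
 (\lambda-1)\sum_{j<J}\lambda^j\mathbf 1_{Q_j}\le2m,\qquad (\lambda-1)\sum_{j<k}\lambda^{j/2}\le3\lambda^{k/2},
\]
and $(\lambda-1)\tau^{-\beta}=c_0$. Together with \eqref{eq:small}, this gives
\[
 \int_{Q_0}\cD_2m\le C(c_0+\eta^2)\int_{Q_0}\cD m+C\tau\lambda^{\min(J,j_*)/2}+C\eta^2.
\]
Add \eqref{eq:weighted}. All integrals are finite, so we may fix $c_0$ small and absorb the integral on the right. Provided that $\eta^2\le\min(c_0,\tau)$, we have shown that \eqref{eq:H} implies
\begin{equation}\label{eq:key}
 \int_{Q_0}\cD m\le C\tau\lambda^{\min(J,j_*)/2}.
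\end{equation}

\textsc{Step 6}: The statement \eqref{eq:H} holds for every $J$.

We may assume $j_*<\infty$. For $j\le j_*$, apply \eqref{eq:key} with $J=j$. By \eqref{eq:level} this gives $b_j\le C\tau$. For small $\tau$, \eqref{eq:osc} and \eqref{eq:link} show that the oscillation of $\xi$ on $\Gamma_{j_*-1}\cup\Gamma_{j_*}$ is at most $\delta_*/4$. The same then holds for $\varrho$, which is a $1$-Lipschitz function of $\xi$. Now $\varrho\le\delta_{j_*-1}\le\frac54\delta_*$ on $\Gamma_{j_*-1}$, and $\varrho>\delta_*$ somewhere on $\Gamma_{j_*}$. Therefore
\begin{equation}\label{eq:start}
 \tfrac34\delta_*\le\varrho\le\tfrac32\delta_*\quad\text{on }\Gamma_{j_*},
\end{equation}
and $(H_{j_*+1})$ holds.

Assume now \eqref{eq:H} for some $J>j_*$. By \eqref{eq:key} and \eqref{eq:level},
\[
 \sum_{j=j_*}^J\lambda^{j-j_*}b_j\le C\tau.
\]
In particular $b_{J-1},b_J\le C\tau$. The first line of \eqref{eq:osc} and \eqref{eq:link} then give $\varrho\ge\delta_*/4$ on $\Gamma_J$. So the second line of \eqref{eq:osc} applies to all of $\Gamma_{j_*},\dots,\Gamma_J$. The oscillation of $\xi$ on their union is at most
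\[
 C\delta_*\sum_{j=j_*}^J\sqrt{b_j}\le C\delta_*\Big(\frac\tau{\lambda-1}\Big)^{1/2}\le C\delta_*\,\tau^{\frac{1-\beta}2}.
\]
Since $\beta<1$, this is at most $\delta_*/4$ for small $\tau$. With \eqref{eq:start} we obtain $(H_{J+1})$.

Thus \eqref{eq:key} holds for every $J$, and $\int_{Q_J}\cD\le C\lambda^{-J/2}$. As $k_J\ge2^{-J}$, the box $Q_J$ contains the disc $B_{c4^{-J}}$. Hence
\[
 \int_{B_r}|\nabla V|^2\le Cr^{2\gamma_0},\qquad\text{where }4^{2\gamma_0}=\lambda^{1/2}.
\]
The same argument works around every point of $B_{1/2}$. Morrey's growth lemma bounds $V$ in $C^{0,\gamma_0}(B_{1/4})$, and Lemma \ref{lem:matrix}(a) gives the theorem with $\gamma=2\gamma_0/p$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:ingredients}]
The frame satisfies
\[
 [e_1,e_2]=-(\pl_1\psi)e_1-(\pl_2\psi)e_2,\qquad \dv e_1=\pl_2\psi,\qquad \dv e_2=-\pl_1\psi.
\]
The symmetry of second derivatives and the system \eqref{eq:flat} therefore read
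\begin{align*}
 \pl_1\xi-\pl_2(sf)+(\pl_1\psi)sf+(\pl_2\psi)\xi&=0,\\
 \pl_1(tf)+\pl_2\zeta+(\pl_2\psi)tf-(\pl_1\psi)\zeta&=0.
\end{align*}
Recall that $\xi$, $\zeta$ and the derivatives of $f$ are orthogonal to $f$. Taking components along $f$, we get
\begin{equation}\label{eq:first}
 \pl_2s-s\,\pl_1\psi=-\xi\cdot\pl_1f,\qquad \pl_1t+t\,\pl_2\psi=\zeta\cdot\pl_2f.
\end{equation}
Taking components orthogonal to $f$, we get
\begin{equation}\label{eq:second}
 s\,\pl_2f=P\pl_1\xi+(\pl_2\psi)\xi,\qquad -t\,\pl_1f=P\pl_2\zeta-(\pl_1\psi)\zeta.
\end{equation}
Here $P\pl_2\zeta=G\,P\pl_2\xi$, where the matrix
\[
 G=\varrho^{p-2}\big(I+(p-2)\varrho^{-2}\xi\otimes\xi\big)
\]
lies between $\varrho^{p-2}I$ and $(p-1)\varrho^{p-2}I$.

\textsc{Ad} (a): The second equation in \eqref{eq:second} gives
\[
 |\pl_1f|\le C\varrho^{p-2}|P\pl_2\xi|+C\varrho^{p-1}|\nabla\psi|\le C\varrho^{\frac{p-2}2}\sqrt\cD.
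\]
The first equation gives $|P\pl_1\xi|\le C\sqrt\cD$. The remaining components are $f\cdot\pl_i\xi=-\xi\cdot\pl_if$, and they are also bounded by $C\sqrt\cD$.

\textsc{Ad} (b): By \eqref{eq:second}, the left-hand side equals
\[
 s|\pl_2f|^2+\tfrac1t\langle GP\pl_2\xi,P\pl_2\xi\rangle-(\pl_2\psi)\,\xi\cdot\pl_2f-\tfrac1t(\pl_1\psi)\,\zeta\cdot P\pl_2\xi.
\]
The first two terms add up to at least $\frac12\cD_2$. The last two are bounded in absolute value by $C\eta\sqrt{\cD_1\cD_2}$.

\textsc{Ad} (c): By (a), the right-hand sides in \eqref{eq:first} are $O(\eta\sqrt\cD)$. It remains to note that $\pl_1t=F''(s)\pl_1s$ with $F''(s)=p-1+O(\eta)$, and that $e_1,e_2$ are $C\eta$-close to the coordinate vectors.

Finally,
\[
 V=s(\eps^2+s^2)^{\frac{p-2}4}f\otimes e_1+v(\xi)\otimes e_2,
\]
so (a) gives $|\nabla V|^2\le C\cD$. Conversely, the singular values of $V$ are close to $1$ and $0$. Hence $s,\psi,f$ are uniformly Lipschitz functions of $V$, and so is $v(\xi)=Ve_2$. Since $|\nabla v(\xi)|\ge\varrho^{\frac{p-2}2}|\nabla\xi|$, we get $\cD\le C|\nabla V|^2$.
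\end{proof}

\section{Regularity in the general case}\label{s:general}

We first remove the restriction on the rank, and then pass to manifolds.

\begin{theorem}\label{th:flat}
There is $\alpha_0>0$ such that, for every $\eps\ge0$, every solution of \eqref{eq:flat} in $B_R$ satisfies
\[
 \sup_{B_{R/2}}|\nabla h|+R^{\alpha_0}[\nabla h]_{C^{0,\alpha_0}(B_{R/2})}\le C\Big(\eps+\Big(\fint_{B_R}|\nabla h|^p\Big)^{1/p}\Big).
\]
\end{theorem}

\begin{proof}
We may assume $\eps>0$. Indeed, the minimizers of $\int W_\eps$ with given boundary values converge weakly, as $\eps\to0$, to the unique minimizer of $\int W_0$. By Theorem \ref{th:C1}, scaling and covering, it suffices to prove
\[
 |\nabla h(x)-\nabla h(0)|\le C|x|^{\alpha_0}\qquad\text{when }\eps+\sup_{B_1}|\nabla h|\le1.
\]

We claim that, for universal $\vartheta,\alpha_1\in(0,1)$, one of the following holds:
\begin{enumerate}[label=(\roman*)]
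\item $\eps+\sup_{B_\vartheta}|\nabla h|\le\frac12$;
\item $|\nabla h(x)-\nabla h(0)|\le C|x|^{\alpha_1}$ in $B_1$.
\end{enumerate}
By Theorem \ref{th:C1}, $\nabla h$ has a universal modulus of continuity near $0$. This gives (i) if $\eps+|\nabla h(0)|\le\frac14$. Otherwise, let $s_1\ge s_2$ be the singular values of $\nabla h(0)$, and let $\eta\le1$ be as in Theorem \ref{th:rankone}.

If $\eps+s_2\le\eta/20$, then $s_1\ge\frac15$. After a rotation, a division by $s_1$ and a fixed dilation, Theorem \ref{th:rankone} applies and gives (ii).

If $\eps+s_2>\eta/20$, then by Lemma \ref{lem:matrix}(c) the derivatives of $h$ solve a uniformly elliptic linear system on a disc of fixed radius. Morrey's H\"older estimate for such systems in the plane \cite{Morrey} gives (ii).

In case (i), replace $(h,\eps)$ by $(2h(\vartheta x)/\vartheta,\,2\eps)$ and repeat. This iteration proves the estimate with $\alpha_0=\min(\alpha_1,\log2/\log\frac1\vartheta)$.
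\end{proof}

The next statement contains Theorem \ref{th:main}.

\begin{theorem}\label{th:manifold}
Let $0\le\eps\le\eps_0$. Every critical point $u$ of $J_{p,\eps}$ is locally $C^{1,\alpha}$, with $\alpha=\alpha(p,d)>0$. On compact subsets of an isothermal chart, its norm is bounded in terms of $p$, $\eps_0$, $\cN$, $\|\phi\|_{C^1}$, $\|\nabla u\|_{L^p}$ and the distance to the boundary. Moreover, $u$ is smooth on the set $\{\eps+s_2>0\}$.
\end{theorem}

\begin{proof}
In this proof the constants may depend on the listed quantities. Fix a disc $B_R=B_R(x_0)$ in the chart, with $R\le1$, and put
\[
 \Lambda(R)=\Big(\fint_{B_R}(1+|\nabla u|^p)\Big)^{1/p}.
\]
Let $h$ solve $\dv\mathbf T(x_0,\nabla h)=0$ in $B_R$, with $h=u$ on $\pl B_R$. By minimality $\fint_{B_R}|\nabla h|^p\le C\Lambda(R)^p$. Since $p>2$, Morrey's embedding gives $\|u-h\|_\infty\le CR\Lambda(R)$.

Test the equation for $h$ and \eqref{eq:EL} with $u-h$. Using Lemma \ref{lem:matrix}(a) and
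\[
 |\mathbf T(x,A)-\mathbf T(x_0,A)|\le CR(1+|A|^{p-1}),
\]
we get
\begin{equation}\label{eq:comparison}
 \fint_{B_R}|\nabla u-\nabla h|^p\le CR\Lambda(R)^{p+1}.
\end{equation}
With Theorem \ref{th:flat}, this yields
\[
 \Lambda(\rho)^p\le C\Lambda(R)^p\big(1+(R/\rho)^2R\Lambda(R)\big)\qquad\text{for }\rho\le R/2.
\]
Now $R\Lambda(R)\le CR^{1-2/p}\to0$. Given $\nu>0$, we can therefore choose $\vartheta\in(0,\frac12)$ such that $\Lambda(\vartheta R)\le\vartheta^{-\nu}\Lambda(R)$ for all small $R$. Hence $\Lambda(R)\le C_\nu R^{-\nu}$.

Apply Theorem \ref{th:flat} and \eqref{eq:comparison} once more, with $\rho=R^{5/4}$:
\[
 \fint_{B_\rho}|\nabla u-(\nabla u)_{B_\rho}|^p\le C_\nu\big(R^{\alpha_0p/4-\nu p}+R^{1/2-\nu(p+1)}\big).
\]
For small $\nu$ both exponents are positive, and Campanato's criterion gives the H\"older estimate. Where $\eps+s_2>0$, the system \eqref{eq:EL} is smooth and elliptic near $\nabla u$, by Lemma \ref{lem:matrix}(c). There $u$ is smooth by the Schauder theory \cite{Morrey}.
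\end{proof}

\begin{openproblem}
Find the optimal exponent $\alpha$ in Theorem \ref{th:main}. Decide whether minimizers of the Schatten energy are locally Lipschitz on domains of dimension at least three, already for the target $\R^d$.
\end{openproblem}

\section{Approximation by diffeomorphisms}\label{s:diffeo}

Let $\cM,\cN$ be closed oriented hyperbolic surfaces, and fix the homotopy class of an orientation-preserving diffeomorphism. We begin with uniqueness, by the usual convexity argument; compare \cite{DU}.

\begin{lemma}\label{lem:unique}
For every $\eps\ge0$, the homotopy class contains exactly one critical point $u_{p,\eps}$ of $J_{p,\eps}$, and it is the minimizer. The map $\eps\mapsto u_{p,\eps}$ is continuous from $[0,\infty)$ to $C^1(\cM,\cN)$.
\end{lemma}

\begin{proof}
Minimizers exist by the direct method, as $W^{1,p}$ embeds compactly in $C^0$. Let $w_0,w_1$ be two critical points. They are $C^1$ by Theorem \ref{th:manifold}. Join them by a geodesic homotopy $w_t=\exp_{w_0}(tX)$.

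In parallel frames, $A(t)=dw_t$ satisfies the Jacobi equation $A''=|X|^2\Pi A$, where $\Pi$ is the projection onto $X^\perp$. Since $W$ is convex and locally $C^{1,1}$, for almost every $t$ we have
\[
 \frac{d^2}{dt^2}W(A)\ge|X|^2\langle T(A),\Pi A\rangle\ge0.
\]
The last inequality is strict unless $|X|^2\Pi A=0$, because $T(A)A^T$ is positive semidefinite and has the same range as $A$.

The energy is thus convex in $t$, and its derivative vanishes at both ends. It follows that $|X|^2\Pi A=0$, and that $A$ and $W(A)$ are affine in $t$. Strict convexity gives $A'=\nabla X=0$, so $|X|$ is constant. If $X\ne0$, then $dw_0$ has rank at most one everywhere, which is impossible for a map of degree one.

Continuity in $\eps$ follows from uniqueness and the uniform estimate in Theorem \ref{th:manifold}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:univalence}(a)]
By Lemma \ref{lem:unique}, it is enough to show that the set $I$ of all $\eps>0$ for which $u_{p,\eps}$ is a diffeomorphism equals $(0,\infty)$. The same lemma shows that $I$ is open.

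\textsc{Step 1}: The set $I$ is not empty.

Put $\nu=\eps^{-2}$. Up to an additive and a multiplicative constant, $W_\eps(A)$ equals
\[
 \frac1{p\nu}\big(\tr(I+\nu A^TA)^{p/2}-2\big).
\]
This expression extends smoothly to $\nu=0$, where it is $\frac12|A|^2$. The harmonic map in our homotopy class is a diffeomorphism by Theorem \ref{th:SY}. Its Jacobi operator is positive definite, since $\cN$ has negative curvature. The implicit function theorem in $C^{2,1/2}$ gives nearby critical points for small $\nu$. By uniqueness, all large $\eps$ belong to $I$.

It remains to prove that $I$ is closed in $(0,\infty)$. Let $\eps>0$ belong to its closure. Then $u=u_{p,\eps}$ is smooth and is a $C^1$ limit of orientation-preserving diffeomorphisms. In particular $\det du\ge0$.

\textsc{Step 2}: The differential of $u$ does not vanish.

Suppose that $du(z_0)=0$, and use conformal coordinates on both surfaces. We have
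\[
 (\eps^2+du^Tdu)^{\frac{p-2}2}=\eps^{p-2}I+B,\qquad |B|\le C|du|^2,\qquad |\nabla B|\le C|du|,
\]
with constants depending on $u$ and $\eps$. The equation then gives $|u_{z\bar z}|\le C|du|^2$ near $z_0$. As $|u_{\bar z}|\le|u_z|$, we get $|\pl_{\bar z}u_z|\le C|u_z|$.

By the similarity principle \cite{Vekua}, $u_z$ is locally the product of a holomorphic function and a nonvanishing continuous function. So either $u_z$ vanishes near $z_0$, or it has an isolated zero of positive winding number. The latter is impossible, because $u_z$ is a uniform limit of nonvanishing functions. Hence the set $\{du=0\}$ is open and closed, and it is empty because $u$ has degree one.

\textsc{Step 3}: The Jacobian of $u$ does not vanish.

Suppose that $\det du(z_0)=0$. By Step 2 the rank at $z_0$ is one, so near $z_0$ we can use the singular frames of Section \ref{s:rankone}. The derivation of \eqref{eq:second} remains valid, with covariant derivatives and with $d\psi$ replaced by the connection form $\omega$ of the frame $e_1,e_2$.

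Let $f^\perp$ be the rotation of $f$ by a right angle, and write $\xi=\sigma f^\perp$ and $\nabla f=\chi f^\perp$. The function $\sigma$ is smooth, and $s\sigma=\det du\ge0$. Equations \eqref{eq:second} become
\[
 s\,\chi(e_2)=\pl_1\sigma+\sigma\,\omega(e_2),\qquad -t\,\chi(e_1)=F''(\sigma)\pl_2\sigma-F'(\sigma)\,\omega(e_1).
\]
Since $\cN$ has curvature $-1$, we have $d\chi(e_1,e_2)=s\sigma$. Also $d\chi(e_1,e_2)=\dv(\chi(e_2)e_1-\chi(e_1)e_2)$. As $F'(\sigma)/\sigma$ is smooth, there is a smooth vector field $b$ such that
\[
 \dv\Big(\frac{\pl_1\sigma}s\,e_1+\frac{F''(\sigma)\,\pl_2\sigma}t\,e_2+\sigma b\Big)=s\sigma.
\]
This is a linear elliptic equation for $\sigma$, because $F''>0$ for $\eps>0$. The function $\sigma$ is nonnegative and vanishes at $z_0$. By the strong maximum principle, it vanishes near $z_0$.

So $\{\det du=0\}$ is open and closed, hence empty. A local diffeomorphism of degree one between closed surfaces is a diffeomorphism, and thus $\eps\in I$.
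\end{proof}

\section{Collapsing of collars}\label{s:collapse}

Let $\cN$ be the double of a hyperbolic one-holed torus with geodesic boundary $\gamma$ of length $L$. We parametrize $\gamma$ by arc length. Let $\cM_\ell$ be obtained by changing this length to $\ell$ and keeping the other Fenchel--Nielsen coordinates. Both surfaces have a reflection across the distinguished geodesic, and we use the natural marking, which commutes with these reflections. We will show that Theorem \ref{th:univalence}(b) and (c) hold for $\cM=\cM_\ell$ with small $\ell$.

The standard collar in $\cM_\ell$ is
\[
 \cC=(\R/\mathbb Z)\times[-Y,Y],\qquad \sinh Y=1/\sinh(\ell/2),
\]
with the metric $\ell^2\cosh^2\!y\,dx^2+dy^2$; see \cite{Buser}. As $\ell\to0$, the surfaces $\cM_\ell\setminus\cC$ converge to two once-punctured tori with cusp neighborhoods removed. They are therefore uniformly bi-Lipschitz to a fixed surface, compatibly with the markings. Hence the homotopy class contains a map $w$ which equals $\gamma(Lx)$ on $\cC$ and is $\Lambda$-Lipschitz outside $\cC$, with $\Lambda$ independent of $\ell$.

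On $\cC$, the singular values of $dw$ are $0$ and
\[
 \lambda(y)\coloneqq\frac L{\ell\cosh y}.
\]
Let $L_p(y)$ be the length of the image under $u_p$ of the circle at height $y$. This curve is homotopic to $\gamma$, so $L_p(y)\ge L$. By Jensen's inequality, the singular values of $du_p$ satisfy
\begin{equation}\label{eq:circles}
 \int_0^1(s_1^p+s_2^p)\,dx\ge\Big(\frac{L_p(y)}L\Big)^p\lambda(y)^p\ge\lambda(y)^p.
\end{equation}
The area of $\cM_\ell$ is $4\pi$. Comparing $u_p$ with $w$ and using \eqref{eq:circles}, we obtain
\begin{equation}\label{eq:excess}
 \int_{\{|y|\le Y'\}}\big(s_1^p+s_2^p-\lambda^p\big)\le8\pi\Lambda^p\qquad\text{for every }Y'\le Y.
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:univalence}(c)]
Fix $\ell$ so small that $Y\ge1$ and $\lambda(1)\ge2\Lambda$. By \eqref{eq:circles} and \eqref{eq:excess},
\[
 \int_{-1}^1\Big(\frac{L_p(y)}L-1\Big)dy\le8\pi\ell^{-1}2^{-p}.
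\]
Suppose $u_p\to u$ uniformly along a sequence $p\to\infty$. Passing to a subsequence, $L_p(y)\to L$ for almost every $y\in(-1,1)$. By lower semicontinuity of length, $u$ maps the circle at such a height to a curve of length $L$ homotopic to $\gamma$. The image of this circle is therefore $\gamma$. By continuity, $u$ maps $\{|y|<1\}$ onto $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:univalence}(b)]
Here $p$ is fixed, and constants may also depend on $\cN$.

\textsc{Step 1}: The map is close to the model.

Multiply the metric of $\cM_\ell$ by $\ell^{-2}$ and put $y=\ell z$. On $\{|z|\le4\}$ the new metric is $\cosh^2(\ell z)\,dx^2+dz^2$, and it converges smoothly to the flat one. In this metric, the bound in \eqref{eq:excess} becomes $8\pi\Lambda^p\ell^{p-2}$, which tends to $0$.

By Theorem \ref{th:manifold}, the maps $u_p$ are precompact in $C^1(\{|z|\le3\})$ as $\ell\to0$. Every limit has equality throughout \eqref{eq:circles}. It maps each circle onto $\gamma$ with $s_1=|\pl_xu|=L$ and $s_2=0$, so it has the form $\gamma(Lx+c)$. In Fermi coordinates around $\gamma$, the map $u_p=(a,g)$ therefore satisfies
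\begin{equation}\label{eq:close}
 |da-L\,dx|+|g|+|dg|\to0\quad\text{uniformly on }\{|z|\le3\}.
\end{equation}
By Lemma \ref{lem:unique}, $u_p$ commutes with the reflections. So $a$ is even and $g$ is odd in $z$.

\textsc{Step 2}: Closed streamlines.

By \eqref{eq:fermi}, the continuous field $S=L^{1-p}\cosh^2\!g\;\mathbf Q\nabla a$ is divergence free. It is uniformly close to $\pl_x$ by \eqref{eq:close}. By symmetry, it has no flux through $\{z=0\}$. Hence $S$ has a single-valued stream function $\sigma$ that is $C^1$-close to $z$. For $|r|\le2$, the level sets $\{\sigma=r\}$ are closed curves of length close to $1$, tangent to $S$.

Define
\[
 \cD=\langle\mathbf Q\nabla g,\nabla g\rangle+g\cosh g\sinh g\,\langle\mathbf Q\nabla a,\nabla a\rangle.
\]
Choose orthonormal frames with $du_p(e_i)=s_if_i$. Let $(m_1,m_2)$ and $(n_1,n_2)$ be the components of the orthonormal vectors $\pl_a/\cosh g$ and $\pl_g$ in the frame $f_1,f_2$. Then
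\begin{gather*}
 \pl_ig=s_in_i,\qquad \mathbf Q\nabla g=\sum_is_i^{p-1}n_ie_i,\\
 S=L^{1-p}\cosh g\sum_is_i^{p-1}m_ie_i.
\end{gather*}
Since $s_1$ is close to $L$ and $s_1^pn_1^2+s_2^pn_2^2\ge s_2^p$, we have
\[
 \cD\ge c\big(g^2+(\pl_1g)^2+s_2^p\big).
\]
The $e_2$-component of $S$ is $O(s_2^{p-1})$. So the derivative $g'$ of $g$ along a level curve satisfies
\[
 |g'|\le C(|\pl_1g|+s_2^p)\le C\sqrt\cD.
\]
Moreover, $\nabla\sigma$ is the rotation of $S$ by a right angle. Taking the determinant of $\mathbf Q\nabla g$ and $S$, we find
\[
 |\langle\mathbf Q\nabla g,\nabla\sigma\rangle|=L^{1-p}\cosh g\,(s_1s_2)^{p-1}\le C\cD^{1-1/p}.
\]

\textsc{Step 3}: The dead core.

Let $E(r)=\int_{\{|\sigma|<r\}}\cD$ for $0<r\le2$. By the coarea formula, $E'(r)$ is comparable to $\int_{\{|\sigma|=r\}}\cD$. On each of the two curves forming $\{|\sigma|=r\}$,
\[
 \sup g^2\le C\int\big(g^2+|g'|^2\big)\le CE'(r).
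\]
Test the second equation in \eqref{eq:fermi} with $g\,\vp(\sigma)$, and let $\vp$ tend to the indicator function of $(-r,r)$. This gives
\[
 E(r)\le C\int_{\{|\sigma|=r\}}|g|\,\cD^{1-1/p}\le CE'(r)^\theta,\qquad \theta=\tfrac32-\tfrac1p>1.
\]
Hence $(E^{1-1/\theta})'\ge c$ wherever $E>0$. If $E(1)>0$, then $E(2)\ge c'>0$. But $E(2)\to0$ as $\ell\to0$, by \eqref{eq:close}. So for small $\ell$ we have $E(1)=0$. This means that $g=0$ on $\{|\sigma|<1\}$, and $u_p$ maps this annulus onto $\gamma$.
\end{proof}

\begin{remark}
For finite $p$ the symmetry is used only to close up the streamlines. We do not know whether $u_p$ is a diffeomorphism for a generic pair of hyperbolic metrics.
\end{remark}

\appendix
\section{Matrix inequalities}\label{s:matrix}

\begin{proof}[Proof of Lemma \ref{lem:matrix}]
For $A\in\R^{d\times2}$, let
\[
 \hat A=\begin{pmatrix}0&A\\A^T&0\end{pmatrix}.
\]
This is a symmetric matrix whose eigenvalues are $\pm s_1$, $\pm s_2$ and, if $d>2$, zero. Let $v(x)=x(\eps^2+x^2)^{\frac{p-2}4}$ for real $x$. The functions $F'$ and $v$ are odd, so $F'(\hat A)=\widehat{T(A)}$ and $v(\hat A)=\widehat{V(A)}$.

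Let $(x_i,a_i)$ and $(y_j,b_j)$ be the eigenvalues and orthonormal eigenvectors of $\hat A$ and $\hat B$. For any functions $\vp,\psi$,
\[
 \big\langle\vp(\hat A)-\vp(\hat B),\psi(\hat A)-\psi(\hat B)\big\rangle=\sum_{i,j}(\vp(x_i)-\vp(y_j))(\psi(x_i)-\psi(y_j))\,(a_i\cdot b_j)^2.
\]
The weights $(a_i\cdot b_j)^2$ are nonnegative and add up to $d+2$. For real $x\ne y$, with constants depending only on $p$,
\begin{equation}\label{eq:scalar}
 \frac{F'(x)-F'(y)}{x-y}\simeq(\eps+|x|+|y|)^{p-2},\qquad \frac{v(x)-v(y)}{x-y}\simeq(\eps+|x|+|y|)^{\frac{p-2}2}.
\end{equation}
This gives (b) and the first inequality in (a). The second inequality in (a) follows from $|v(x)-v(y)|^2\ge c|x-y|^p$ and H\"older's inequality.

For (c), write $A$ in its singular bases. The eigenvalues of $D^2W(A)$ are
\[
 F''(s_1),\qquad F''(s_2),\qquad \frac{F'(s_1)\pm F'(s_2)}{s_1\pm s_2},
\]
together with $F'(s_1)/s_1$ and $F'(s_2)/s_2$ if $d>2$. The bounds follow from \eqref{eq:scalar}. Smoothness holds because $\eps^2+A^TA$ is positive definite.
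\end{proof}

\begin{thebibliography}{99}

\bibitem{AJK} T. Adamowicz, J. J\"a\"askel\"ainen, A. Koski, \emph{The Rad\'o--Kneser--Choquet theorem for $p$-harmonic mappings between Riemannian surfaces}, Rev. Mat. Iberoam. 36 (2020), 1779--1834.

\bibitem{ADS} S. N. Antontsev, J. I. D\'iaz, S. Shmarev, \emph{Energy methods for free boundary problems}, Birkh\"auser, 2002.

\bibitem{BB} P. Bousquet, L. Brasco, \emph{$C^1$ regularity of orthotropic $p$-harmonic functions in the plane}, Anal. PDE 11 (2018), 813--854.

\bibitem{Buser} P. Buser, \emph{Geometry and spectra of compact Riemann surfaces}, Birkh\"auser, 1992.

\bibitem{CF} R. R. Coifman, C. Fefferman, \emph{Weighted norm inequalities for maximal functions and singular integrals}, Studia Math. 51 (1974), 241--250.

\bibitem{DU} G. Daskalopoulos, K. Uhlenbeck, \emph{Analytic properties of stretch maps and geodesic laminations}, arXiv:2205.08250.

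\bibitem{DU2} G. Daskalopoulos, K. Uhlenbeck, \emph{Best Lipschitz maps and earthquakes}, preprint, 2024.

\bibitem{DiB} E. DiBenedetto, \emph{Degenerate parabolic equations}, Springer, 1993.

\bibitem{HL} R. Hardt, F.-H. Lin, \emph{Mappings minimizing the $L^p$ norm of the gradient}, Comm. Pure Appl. Math. 40 (1987), 555--588.

\bibitem{IKO} T. Iwaniec, A. Koski, J. Onninen, \emph{Isotropic $p$-harmonic systems in 2D: Jacobian estimates and univalent solutions}, Rev. Mat. Iberoam. 32 (2016), 57--77.

\bibitem{IM} T. Iwaniec, J. J. Manfredi, \emph{Regularity of $p$-harmonic functions on the plane}, Rev. Mat. Iberoam. 5 (1989), 1--19.

\bibitem{LR} P. Lindqvist, D. Ricciotti, \emph{Regularity for an anisotropic equation in the plane}, Nonlinear Anal. 177 (2018), 628--636.

\bibitem{MM} K. Mazowiecka, M. Mi\'skiewicz, \emph{Regularity of minimizing $p$-harmonic maps into spheres and sharp Kato inequality}, arXiv preprint, February 2023.

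\bibitem{MMT} K. Mazowiecka, M. Mi\'skiewicz, P. Tokarczuk, \emph{Regularity of minimizing $p$-harmonic maps from $B^3$ to $\mathbb S^3$}, arXiv:2609.27516.

\bibitem{Morrey} C. B. Morrey, \emph{Multiple integrals in the calculus of variations}, Springer, 1966.

\bibitem{Sampson} J. H. Sampson, \emph{Some properties and applications of harmonic mappings}, Ann. Sci. \'Ecole Norm. Sup. (4) 11 (1978), 211--228.

\bibitem{SY} R. Schoen, S.-T. Yau, \emph{On univalent harmonic maps between surfaces}, Invent. Math. 44 (1978), 265--278.

\bibitem{Thurston} W. P. Thurston, \emph{Minimal stretch maps between hyperbolic surfaces}, arXiv:math/9801039.

\bibitem{Uhlenbeck} K. Uhlenbeck, \emph{Regularity for a class of non-linear elliptic systems}, Acta Math. 138 (1977), 219--240.

\bibitem{Vekua} I. N. Vekua, \emph{Generalized analytic functions}, Pergamon Press, 1962.

\bibitem{Widman} K.-O. Widman, \emph{H\"older continuity of solutions of elliptic systems}, Manuscripta Math. 5 (1971), 299--308.

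\end{thebibliography}

\end{document}
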